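\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\DD}{\mathbb D}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sw}{\'Swi\c{a}tek}

\begin{document}
\title{On Boundaries of Relatively Compact Siegel Disks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a holomorphic map from an open set $U\subset\Chat$ to $\Chat$, and let $\Delta$ be a fixed Siegel disk of $f$ whose closure lies in $U$. Such a disk is called {\it relatively compact}. Write $\theta=[a_1,a_2,\ldots]$ for its rotation number. We are concerned with three assertions:

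\medskip
({\bf Q}) ``If $\theta$ is of bounded type, then $\partial\Delta$ is a quasicircle.''

({\bf C}) ``If $\theta$ is a Herman number, then $\partial\Delta$ contains a critical point.''

({\bf J}) ``$\partial\Delta$ is a Jordan curve.''
\medskip

For cubic polynomials, Zakeri \cite{Za1} proved ({\bf Q}) and the bounded type case of ({\bf C}). Since then ({\bf Q}) has been established for rational maps and for several families of entire maps. Assertion ({\bf C}) has remained a conjecture even for polynomials and Diophantine $\theta$. For rational maps, ({\bf J}) is the Douady--Sullivan conjecture. We prove ({\bf C}) and ({\bf Q}) with no further hypothesis on $f$, and ({\bf J}) for almost every $\theta$.

\medskip\noindent
{\bf Theorem \ref{herman}.} {\it The boundary of a relatively compact Siegel disk whose rotation number is a Herman number contains a critical point.}

\medskip\noindent
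{\bf Theorem \ref{jordan}.} {\it Put
\begin{equation}\label{bn}
b_n=\sum_{j\geq1}(9/10)^j\log(1+a_{n+j}).
\end{equation}
If $\liminf b_n<\infty$, as is the case for almost every $\theta$, then every relatively compact Siegel disk of rotation number $\theta$ is a Jordan domain.}

\medskip\noindent
{\bf Theorem \ref{quasi}.} {\it The boundary of a relatively compact Siegel disk of bounded type is a quasicircle which contains a critical point.}

\medskip
The first theorem comes from a fact which involves no arithmetic: if there is no critical point on $\partial\Delta$, then $\Chat\smallsetminus\overline\Delta$ is connected and $f$ is injective near $\overline\Delta$ (Theorem \ref{full}). All three apply to every Siegel disk and Herman ring of a rational map, and to every bounded Siegel disk of an entire map (Corollary \ref{global}).

Recall that $\theta$ is of {\it bounded type} if $\sup a_n<\infty$. It is a {\it Herman number} if every orientation-preserving analytic circle diffeomorphism of rotation number $\theta$ is analytically conjugate to a rotation. Diophantine numbers, and hence almost all numbers, have this property \cite{He1,Yo}.

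Ghys \cite{Gh} proved ({\bf C}) when $\partial\Delta$ is a Jordan curve. Herman \cite{He2} proved it when $f$ is injective on $\partial\Delta$, and for unicritical polynomials. Rogers \cite{Ro} showed that a polynomial counterexample would have a Lakes of Wada boundary, with a critical point in one of the lakes. Ch\'eritat and Roesch \cite{CR}, who state ({\bf C}) as a conjecture for rational maps, settled the case of polynomials with two finite critical values; see \cite{BF} for entire maps. For arbitrary $f$, the bounded type case is due to Graczyk and \Sw\ \cite{GS}.

Assertion ({\bf Q}) was proved for quadratic polynomials by Douady, Ghys, Herman and \Sw\ (see \cite{Do}), for all polynomials by Shishikura (unpublished), and for rational maps by G.~Zhang \cite{Zh1}. Particular families of transcendental maps are treated in \cite{Za2,CE,YZZ}, where the boundedness of $\Delta$ is part of the conclusion. All these proofs use quasiconformal surgery on a global model adapted to the family.

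Outside bounded type, ({\bf J}) is known when $\log a_n=O(\sqrt n)$, by Petersen and Zakeri \cite{PZ} for quadratic polynomials and by G.~Zhang \cite{Zh2} for all polynomials. It is also known for quadratic polynomials of sufficiently high type \cite{Che,SY}. Uniform a priori bounds have been obtained by Dudko and Lyubich \cite{DL} for quadratic polynomials, and by Dudko, Luo and R.~Zhang \cite{DLZ} for a multicritical class of polynomials. The last paper lists ({\bf C}) and ({\bf J}) for polynomials as conjectures.

The hypotheses in ({\bf Q}) and ({\bf C}) are the natural ones. A quasicircle boundary through a critical point forces bounded type \cite{Pe}. For quadratic polynomials of high type, the Herman condition is necessary in ({\bf C}) \cite{Che,SY}. The exponential family shows that relative compactness cannot be dropped \cite{He2}.

{\it We do not prove the Douady--Sullivan conjecture for all rotation numbers.} In our local setting some restriction on $\theta$ is unavoidable, because Ch\'eritat \cite{Ch} has constructed a relatively compact Siegel disk bounded by a pseudo-circle. We do not claim that the restriction in Theorem \ref{jordan} is optimal. It neither implies nor is implied by the condition $\log a_n=O(\sqrt n)$.

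We use no surgery. As in the work of Shishikura and Zhang, we look for estimates which are uniform over the analytic invariant curves inside $\Delta$. Finding one place with good geometry and spreading it by pull-backs is the method of Herman and \Sw\ \cite{He3,Sw}, carried over to quasicircles in \cite{Pe}. The scheme in which degeneration at one scale forces worse degeneration at a finer scale comes from the near-degenerate regime of Kahn and Lyubich \cite{KL}, applied to rotation domains in \cite{DL,Lim}. In particular, Proposition \ref{rays} plays the part of the Covering Lemma and the Quasi-Additivity Law of \cite{KL}, and Proposition \ref{cross} is akin to the localization arguments of \cite{DL}. We prove both directly. Apart from the definition of Herman numbers, we rely only on classical function theory, for which see \cite{GM,Po}.

The paper is arranged as follows. In Section \ref{s2} we write $f$ as a univalent map followed by a rational map, so that finitely many points govern all the singularities of $f^{-1}$. In Section \ref{s3} we obtain real bounds for an invariant curve, provided that short arcs have small harmonic measure as seen from these points. In Section \ref{s4} we show that, in the absence of critical points, this proviso persists up to $\partial\Delta$. This gives ({\bf C}).

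The remaining sections allow critical points on the boundary. Section \ref{s5} measures degeneration by counting hyperbolic balls and controls this count under pull-backs. Section \ref{s6} shows that degeneration is always detected by a single internal ray. Section \ref{s7} shows that a degenerate ray is much more degenerate at a finer scale, which yields the a priori bound. Section \ref{s8} deduces ({\bf Q}) and the almost sure form of ({\bf J}).

\section{Factoring the Map}\label{s2}

A {\it rotation disk} of $f$ is a domain $\Delta\subset U$ with a conformal isomorphism $\phi:\DD\to\Delta$ such that $f(\phi(\zeta))=\phi(e^{2\pi i\theta}\zeta)$, where $\theta$ is irrational. A {\it Siegel disk} is a maximal rotation disk. From now on $\Delta$ is a rotation disk with $\overline\Delta\subset U$. Maximality will be used only to find critical points. Note that $\overline\Delta\neq\Chat$. Otherwise $f$ would be a rational map which is injective on a dense open set, hence a M\"obius map, and $\Delta$ would be a round disk.

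\medskip\noindent
{\bf Notation and Terminology.} Angles belong to $\mathbb R/\mathbb Z$, and $I(x,s)$ is the open arc of center $x$ and length $2s$. Let $q_n$ be the denominators of the convergents of $\theta$, and put $t_n=1/q_n$. We consider only those $n$ for which $q_n\geq200$. Recall that
$$q_{n+2}\geq2q_n,\qquad q_{n+1}\leq(1+a_{n+1})q_n,\qquad \dist(q_n\theta,\mathbb Z)<t_n,$$
and that the points $k\theta$, $0\leq k<q_n$, cut the circle into arcs of length between $t_n/2$ and $2t_n$. Hence, for positive integers $M$ and $\lambda$,
\begin{equation}\label{mult}
\#\{0\leq k<\lambda q_n:\ u\in I(x+k\theta,Mt_n)\}\leq(4M+1)\lambda\quad\text{for all }u,x.
\end{equation}
Hyperbolic metrics have curvature $-1$.

\begin{lem}[Factorization]\label{factor}
There are a neighborhood $N$ of $\overline\Delta$, a univalent map $\varphi:N\to\Chat$ and a rational map $R$ such that $f=R\circ\varphi$ on $N$. If $f$ has no critical point on $\partial\Delta$, we can arrange that $R$ has no critical value on $\partial\Delta$.
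\end{lem}

\begin{proof}
This is a standard use of Runge's theorem. Choose a coordinate in which $\overline\Delta\subset\CC$, and bounded domains $\overline\Delta\subset N\Subset N_1\Subset N_2\Subset U$ with $f(\overline{N_2})\subset\CC$. Let $P$ be the monic polynomial whose zeros, with multiplicity, are those of $f'$ in $\overline{N_2}$. Let $P_1$ be a polynomial such that $(f-P_1)/P^2$ is holomorphic near $\overline{N_2}$. Approximating this quotient by a rational function, we find a rational map $R=f+P^2h$, with $h$ holomorphic and as small as we wish on $N_2$.

We look for $\varphi$ in the form $\varphi(z)=z+P(z)u(z)$. By Taylor's formula, the equation $R\circ\varphi=f$ follows from
$$h(z)+\frac{R'(z)}{P(z)}\,u+G(z,u)\,u^2=0,$$
where $G$ is holomorphic and bounded, independently of $h$, for $z\in N_1$ and $u$ small. The function $R'/P=f'/P+2P'h+Ph'$ is bounded away from zero on $N_1$. So the equation has a unique small solution $u(z)$, which is holomorphic and tends to zero with $h$. When $h$ is small, $\varphi$ is close to the identity on $N_1$, hence univalent on $N$.

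If there is no critical point on $\partial\Delta$, shrink $N_2$ so that $P=1$. We may then add a small constant to $R$. Since $\partial\Delta$ is nowhere dense, a generic constant moves all critical values off it.
\end{proof}

We treat the two factors alike. Regard $\varphi$ as a map from a sphere $S_0\supset N$ to a second sphere $S_1$, and $R$ as a map $S_1\to S_0$. Let $p$ stand for $\varphi$ on $N$ and for $R$ on $S_1$. Parametrize the disk $\varphi(\Delta)\subset S_1$ by $\zeta\mapsto\varphi(\phi(e^{-\pi i\theta}\zeta))$. Then $p$ interchanges the two disks and acts in these parameters as the rotation by $\theta/2$. On either sphere we write $\Delta$ for the disk, $\phi$ for its parametrization, and $f$ for $p^{\circ2}$. We choose coordinates so that {\it the center $\phi(0)$ is at $\infty$ on both spheres}.

For $r<1$, put
$$\Delta_r=\phi(r\DD),\qquad\Omega_r=\Chat\smallsetminus\overline{\Delta_r},\qquad\Phi_r(x+iy)=\phi\big(re^{2\pi i(x+iy)}\big).$$
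For $y\geq0$, the point $\Phi_r(x+iy)$ is said to have {\it angle} $x$ and {\it depth} $y$. An arc $T$ of angles is always attached to one of the spheres, and is identified with $\Phi_r(T)\subset\partial\Omega_r$. Thus $pT$ is the arc $T+\theta/2$ on the other sphere. For $z\in\Omega_r$, let $\omega_z$ be the harmonic measure of $\Omega_r$ at $z$, viewed as a measure on angles.

\medskip\noindent
{\bf Definition (Base Points).} The {\it singular set} $E$ consists of the critical values of $R$ in $S_0$ and the compact set $S_1\smallsetminus\varphi(N)$. Every germ of $p^{-1}$ extends to any simply connected domain which avoids $E$. Fix a finite set $V$ of {\it base points}, disjoint from both disks, with the following properties:
\begin{itemize}
\item $V\cap S_0$ contains the critical values of $R$ which are not in $\Delta$.
\item $V\cap S_1$ is disjoint from $\overline\Delta$, and each point of $E\cap S_1$ is within distance $1$ of a base point, in the hyperbolic metric of $S_1\smallsetminus\overline\Delta$.
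\end{itemize}
Fix $r_0\in[1/2,1)$ so that the critical values in $\Delta$ lie in $\Delta_{r_0}$. We always take $r_0\leq r<1$. On each sphere put
$$\omega=3\sum_{v\in V}\omega_v,$$
the sum being over the base points of that sphere. This measure has mass at most $3\#V$. By Harnack's inequality,
\begin{equation}\label{dom}
\omega_z\leq\omega\qquad\text{for all }z\in E\cap\Omega_r.
\end{equation}

The letters $C$ and $c$ denote positive constants which may depend on the choices just made, {\it but never on $r$, $n$ or the arcs involved}. Any other dependence is displayed, as in $C(L)$.

\section{Pulling Back Arcs}\label{s3}

In this section we prove real bounds for the outer harmonic measure of $\partial\Delta_r$, at any scale on which $\omega$ is small.

\medskip\noindent
{\bf Definition (Lenses).} For an arc $T$ and $0\leq\kappa<1$, the simply connected domain $H(T,\kappa)=\{z\in\Omega_r:\omega_z(T)>\kappa\}$ is called a {\it lens}. If $\Omega_r$ is mapped onto the upper half-plane with $T$ going to $(0,\infty)$, then $1-\omega_z(T)=(\arg z)/\pi$. For a subarc $M\Subset T$, let $\ell(M,T)$ be the integral of $dx/x$ over $M$ in this coordinate. If instead $\Omega_r$ is mapped onto $\DD$, and $\xi_1,\ldots,\xi_4$ are the images of the four endpoints in order, then
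\begin{equation}\label{ptol}
e^{\ell(M,T)}-1=\frac{|\xi_2-\xi_3|\,|\xi_1-\xi_4|}{|\xi_1-\xi_2|\,|\xi_3-\xi_4|}.
\end{equation}

\begin{lem}[Lens Lemma]\label{lens}
Suppose $\kappa=\omega(T)<1$. The branch of $p^{-1}$ given near $T$ by the rotation of $\Delta$ extends to $H(T,\kappa)$, maps it into $\Omega_r$, and satisfies
$$1-\omega_{p^{-1}z}(p^{-1}T)\leq\frac{1-\omega_z(T)}{1-\kappa},\qquad\ell(p^{-1}M,p^{-1}T)\leq\frac{\ell(M,T)}{1-\kappa}.$$
\end{lem}

\begin{proof}
By \eqref{dom} the lens avoids $E$, so the branch extends. Its image avoids $\overline{\Delta_r}$, since $p$ maps $\overline{\Delta_r}$ to $\overline{\Delta_r}$. The function $z\mapsto\omega_{p^{-1}z}(p^{-1}T)$ is positive and harmonic in the lens and equals $1$ on $T$. It therefore dominates the harmonic measure of $T$ in the lens, which is $(\omega_z(T)-\kappa)/(1-\kappa)$. This is the first inequality. Both of its sides vanish on $T$. Comparing their normal derivatives and integrating over $M$ gives the second.
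\end{proof}

Let $\mu_n(r)$ be the maximum of $\omega(T)$ over all arcs $T$ of length $t_n$ on both spheres. Put $\eta=1/100$.

\begin{cor}\label{iter}
Suppose $\mu_n(r)\leq\eta$. Let $T$ have length at most $30t_n$, and let $0\leq k\leq q_n$. Then
$$\ell(M-k\theta,T-k\theta)\leq C\,\ell(M,T).$$
Moreover, there is a constant $c_0>0$ such that the branch $f^{-k}$ extends to $H(T,1-c_0)$ and maps it into $H(T-k\theta,1/2)$.
\end{cor}

\begin{proof}
The numbers $\kappa_j=\omega(p^{-j}T)$, $0\leq j<2q_n$, are at most $1/2$, and their sum is bounded by \eqref{mult}. Hence $\prod(1-\kappa_j)^{-1}\leq C$. Apply Lemma \ref{lens} repeatedly, with $c_0=1/(2C)$.
\end{proof}

\begin{lem}[Doubling]\label{double}
Suppose $\mu_n(r)\leq\eta$, and let $v\in V$. If $J$ and $J'$ are arcs of length $10t_n$ on the sphere of $v$ whose centers are at most $6t_n$ apart, then $\omega_v(J)\leq C\,\omega_v(J')$.
\end{lem}

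\begin{proof}
Write $t=t_n$, and use \eqref{ptol} with $v$ mapped to $0$. Arcs of length at most $30t$ then occupy less than half of the unit circle, so their chords are comparable to their $\omega_v$-measures. Choose $x_0$ which minimizes $\omega_v(I(x_0,4t))$. By \eqref{ptol},
$$\ell(I(x_0,4t),I(x_0,12t))\leq C.$$
Given $x$, choose $0\leq k<q_n$ so that $x_0-k\theta$ is within $t$ of $x$. Corollary \ref{iter} and the monotonicity of $\ell$ give $\ell(I(x,3t),I(x,13t))\leq C$. By \eqref{ptol} again, any arc of length $6t$ has $\omega_v$-measure at most $C$ times that of either adjacent arc of length $10t$. Finally, $J$ is covered by $\overline{J'}$ and an arc of length $6t$ adjacent to $J'$.
\end{proof}

\section{Siegel Disks with No Critical Point on Their Boundary}\label{s4}

Suppose that $f$ has no critical point on $\partial\Delta$. By Lemma \ref{factor}, we can take $V$ disjoint from $\overline\Delta$ on both spheres. We do so throughout this section.

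For $v\in V$, let $\psi_r:\DD\to\Omega_r$ be the Riemann map with $\psi_r(0)=v$ and $\psi_r'(0)>0$. By Carath\'eodory's kernel theorem, $\psi_r$ converges as $r\to1$ to a Riemann map $\psi$ of the component $G_v$ of $\Chat\smallsetminus\overline\Delta$ which contains $v$.

The idea is to examine the first radius at which the hypothesis of Lemma \ref{double} is about to fail. At that radius the real bounds still hold, and they force a point of $G_v$ to be recurrent.

\begin{prop}\label{noatom}
There is an $n$ such that $\mu_n(r)<\eta$ for all $r\in[r_0,1)$.
\end{prop}

\begin{proof}
Each $\mu_n$ is continuous, and $\mu_n\to0$ uniformly on compact subsets of $[r_0,1)$. If the claim fails, then for every large $n$ there is an $r_n$ with $\mu_n(r_n)=\eta$, and $r_n\to1$. Along a subsequence, there are a fixed $v\in V$ and angles $x_n$ such that, for $r=r_n$,
$$\omega_v(J_n)\geq c,\qquad J_n=I(x_n,5t_n).$$
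Put $T_n=I(x_n,15t_n)$. By Lemma \ref{double}, both components of $T_n\smallsetminus J_n$ have $\omega_v$-measure at least $c$, and so does $J_n-q_n\theta$.

By Corollary \ref{iter}, the map $g_n=\psi_{r_n}^{-1}\circ f^{-q_n}\circ\psi_{r_n}$ is defined on $\psi_{r_n}^{-1}(H(T_n,1-c_0))$. Extend it by reflection to the double of this lens. After passing to a subsequence, the doubled lenses converge to a domain which contains the limit of the arcs $J_n$ as a compact subset. Each $g_n$ omits half of the unit circle, so we may assume that the $g_n$ converge locally uniformly. The limit is not constant, since $g_n$ maps $J_n$ onto an arc of definite length. Hence the branches $f^{-q_n}$ converge, on some disk in $G_v$, to a nonconstant map $\chi$.

Take $z$ in this disk and put $\zeta=\chi(z)$. By Hurwitz's theorem there are points $z_n\to z$ with $f^{-q_n}(z_n)=\zeta$, for large $n$ in the subsequence. If $n<m$ are two such indices, then
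$$z_n=f^{\circ q_n}(\zeta)=f^{-(q_m-q_n)}(z_m).$$
So Corollary \ref{iter}, applied with $r=r_m$, gives $\omega_{z_n}(T_m-(q_m-q_n)\theta)>1/2$. Since $z_n\to z$ in $G_v\subset\Omega_{r_m}$, Harnack's inequality gives an $n_0$, independent of $m$, such that
$$\omega_z(T_m-(q_m-q_n)\theta)>1/4\qquad(n_0\leq n<m).$$
For fixed $m$, these arcs cover no point more than $61$ times, by \eqref{mult}. Thus there are at most $244$ such indices $n$. This is absurd for large $m$.
\end{proof}

\begin{thm}[No critical point implies injectivity]\label{full}
Let $\Delta$ be a relatively compact rotation disk of $f$, of any irrational rotation number. If $f$ has no critical point on $\partial\Delta$, then $\Chat\smallsetminus\overline\Delta$ is connected and $f$ is injective in a neighborhood of $\overline\Delta$.
\end{thm}

\begin{proof}
Let $v,v'\in S_0\smallsetminus\overline\Delta$. We may include them in $V$. Fix $n$ as in Proposition \ref{noatom}. By Lemma \ref{double}, both $\omega_v$ and $\omega_{v'}$ give every arc of length $10t_n$ a mass bounded below independently of $r$.

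The perpendicular bisector of the geodesic from $v$ to $v'$ in $\Omega_r$ divides the circle of angles into two arcs. If the distance from $v$ to $v'$ were large, one arc would have small $\omega_v$-measure and the other small $\omega_{v'}$-measure. But one of them has length at least $1/2$. So the distance stays bounded as $r\to1$, and therefore $v'\in\psi(\DD)=G_v$. This proves connectivity.

It follows that $\overline\Delta$ has a Jordan neighborhood $W$ in which all critical values of $R$ belong to $\Delta_{r_0}$. The branch $\varphi\circ(f|_\Delta)^{-1}$ of $R^{-1}$ is single-valued on $\Delta\smallsetminus\overline{\Delta_{r_0}}$. It therefore extends to the annulus $W\smallsetminus\overline{\Delta_{r_0}}$, hence to $W$. Near $\overline\Delta$ it takes values in $\varphi(N)$. Composing with $\varphi^{-1}$, we obtain a holomorphic inverse of $f$ near $\overline\Delta$.
\end{proof}

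\begin{thm}[Herman numbers force a critical point]\label{herman}
The boundary of a relatively compact Siegel disk whose rotation number is a Herman number contains a critical point.
\end{thm}

\begin{proof}
Suppose not. With Theorem \ref{full} in hand, Herman's argument \cite{He2} applies; we recall it. The map $f$ is injective on a Jordan neighborhood of $\overline\Delta$ and preserves $\overline\Delta$ and each $\overline{\Delta_r}$. For $r$ near $1$, the maps $\psi_r^{-1}\circ f\circ\psi_r$ thus extend by reflection to a fixed annulus around the unit circle. They converge there to the extension $g$ of $\psi^{-1}\circ f\circ\psi$. So $g$ is an analytic circle diffeomorphism with rotation number $-\theta$, and hence is analytically linearizable.

Consequently $f$ has invariant Jordan curves which surround $\overline\Delta$ and lie arbitrarily close to it. Such a curve bounds a Jordan domain on which $f$ is a conformal automorphism fixing the center. This is a rotation disk larger than $\Delta$, a contradiction.
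\end{proof}

\section{Sectors and Covering Numbers}\label{s5}

We now drop the assumption on critical points. Cross-ratios in $\Omega_r$ are no longer enough, so we work with domains which reach into $\Delta_r$.

\medskip\noindent
{\bf Definition (Sectors).} For an open arc $T$ of length at most $1/2$, put
$$\Sigma_T=\Phi_r(T+i[0,\infty)),\qquad D_T=\Omega_r\cup\Sigma_T.$$
Then $D_T$ is a simply connected domain in $\CC$, it increases with $T$, and $p^{-1}(D_{pT})\subset D_T$. Let $d_T$ be its hyperbolic distance, and put $\delta_T(z)=\dist(z,\partial D_T)$. For $X\subset D_T$, the {\it covering number} $N_T(X)$ is the least number of closed $d_T$-balls of radius $1$ needed to cover $X$.

\medskip
We use the following consequences of Koebe's theorems without comment. The hyperbolic density of $D_T$ is comparable to $1/\delta_T$, and varies by a bounded factor on sets of bounded $d_T$-diameter. Such a set can be covered by boundedly many Euclidean disks $W$ whose concentric doubles $2W$ lie in $D_T$. Also, changing the radius $1$ in the definition of $N_T$ changes it by a bounded factor.

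For $z\in\overline{\Delta_r}\smallsetminus\{\infty\}$, define $\omega_z$ to be the unit mass at the angle of $z$. From now on, {\it we add to $V$ the critical values of $R$ in $\Delta\smallsetminus\{\infty\}$}, and enlarge $\omega$ accordingly. Lemma \ref{lens} remains true, and each point of $E\cap D_T$ is within $d_T$-distance $1$ of a point of $V\cap D_T$.

\begin{lem}\label{beurling}
If $z\in\Sigma_T$ and $w\in D_T$, then $\omega_w(T)\geq\frac12e^{-d_T(z,w)}$.
\end{lem}

\begin{proof}
This is trivial for $w\in\Sigma_T$. Otherwise $\omega_w(T)$ is the harmonic measure of $\Sigma_T$ in $D_T\smallsetminus\Sigma_T$, and $\Sigma_T$ contains a path from $z$ to $\partial D_T$. Map $D_T$ onto $\DD$ with $w$ going to $0$. Beurling's projection theorem gives $\omega_w(T)\geq\frac2\pi\arcsin e^{-d_T(z,w)}$.
\end{proof}

For $w\in D_T$, put $\varepsilon_T(w)=\sum_{v\in V\cap D_T}e^{-d_T(w,v)}$. The lemma shows that
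\begin{equation}\label{eps}
\varepsilon_T(w)\leq C\,\omega(T)\qquad\text{whenever }d_T(w,\Sigma_T)\leq2.
\end{equation}

\begin{lem}\label{onestep}
If $\varepsilon=\varepsilon_{pT}(w)$ is less than a suitable constant, then every germ of $p^{-1}$ at $w$ has derivative at most $1+C\varepsilon^2$, measured in the hyperbolic metrics of $D_{pT}$ and $D_T$.
\end{lem}

\begin{proof}
Map $D_{pT}$ onto $\DD$ with $w$ going to $0$. The singular set is then covered by at most $\#V$ closed disks of radius $C\varepsilon$ centered on the unit circle. Remove them from $\DD$, and let $G$ be the component of $0$ in what remains. It is simply connected, so the germ extends to a map $G\to D_T$. If $\rho$ is the conformal radius of $G$ at $0$, then $\log(1/\rho)$ is the integral of $\log(1/|\zeta|)$ against the harmonic measure of $G$ at $0$. The integrand is $O(\varepsilon)$, and it vanishes off a set of harmonic measure $O(\varepsilon)$. Hence $\rho\geq1-C\varepsilon^2$, and the Schwarz lemma finishes the proof.
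\end{proof}

\begin{prop}[Pull-Back Estimates]\label{pull}
Put $T_j=p^{\circ j}T$, and suppose that $\sum_{j=1}^k\omega(T_j)\leq L$.
\begin{enumerate}
\item[(a)] For every $X\subset\Sigma_T$, we have $N_T(X)\leq C(L)\,N_{T_k}(p^{\circ k}X)$.
\item[(b)] There is a set $Y\subset\Sigma_T$ with $N_T(Y)\leq C(L)$ and the following property. If $z\in\Sigma_T\smallsetminus Y$, then the germ of $p^{-k}$ which sends $p^{\circ k}z$ to $z$ extends to a $2$-Lipschitz map from the unit $d_{T_k}$-ball about $p^{\circ k}z$ into $(D_T,d_T)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Call the index $j$ {\it light} if $\omega(T_j)$ is less than a small constant, and {\it heavy} otherwise. There are at most $CL$ heavy indices.

Let $j$ be light. By Lemma \ref{beurling}, the unit neighborhood of $\Sigma_{T_j}$ lies in $\Sigma_{T_j}\cup H(T_j,\omega(T_j))$. By Lemma \ref{lens}, the branch $p^{-1}:\Sigma_{T_j}\to\Sigma_{T_{j-1}}$ extends to this neighborhood. By \eqref{eps} and Lemma \ref{onestep}, its derivative there is at most $1+C\omega(T_j)$. So a subset of the sector of diameter at most $e^{-CL}$ keeps diameter at most $1$ when pulled back through a run of consecutive light indices. Such a run multiplies covering numbers by at most $C(L)$.

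It remains to see that a single arbitrary step multiplies them by at most $C$. Suppose first that the step is $R^{-1}$. Enlarge a given unit ball in $D_{T_j}$ to a concentric closed ball $B$ of radius at most $2$ whose boundary stays at distance at least $c$ from the critical values. By the Schwarz lemma, $R^{-1}(\partial B)$ consists of at most $\deg R$ disjoint Jordan curves of bounded length in $D_{T_{j-1}}$. The compact set $R^{-1}(B)$ has its boundary on these curves. It therefore lies in the union of the closed disks they bound in $D_{T_{j-1}}$, and each of these disks has bounded diameter.

Suppose next that the step is $\varphi^{-1}$. The complement of $D_{T_j}$ is a continuum of spherical diameter at least $c$, so $d_{T_j}$ dominates a constant multiple of the spherical distance. Hence $\Sigma_{T_j}$ is at $d_{T_j}$-distance at least $c$ from $E$. The Schwarz lemma, applied to $\varphi^{-1}$ on balls of this radius, gives the claim.

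(b) Fix a large number $\rho=\rho(L)$. Let $Y$ be the set of $z\in\Sigma_T$ such that $d_{T_j}(p^{\circ j}z,V\cap D_{T_j})\leq\rho$ for some $1\leq j\leq k$. By Lemma \ref{beurling}, only indices with $\omega(T_j)\geq e^{-\rho}$ can occur, and there are at most $Le^\rho$ of them. By (a), each contributes at most $C(L)$ to $N_T(Y)$.

Let $z\notin Y$. The ball of radius $2$ about $p^{\circ j}z$ avoids $E$. By \eqref{eps}, the supremum $\varepsilon_j$ of $\varepsilon_{T_j}$ on this ball is at most $C\min\{e^{-\rho},\omega(T_j)\}$. Thus $\sum\varepsilon_j^2\leq CLe^{-\rho}$, and we choose $\rho$ so that $\prod(1+C\varepsilon_j^2)\leq2$. By Lemma \ref{onestep} and induction, the successive pull-backs of the unit ball about $p^{\circ k}z$ stay in these balls of radius $2$, and their composition is $2$-Lipschitz.
\end{proof}

By \eqref{mult}, the proposition applies to $f^{\circ k}$ with $L=C\lambda$ whenever $T$ has length at most $60t_n$ and $0\leq k<\lambda q_n$. From now on all arcs are on $S_0$, and $T_k$ denotes $T+k\theta$.

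\section{Crossing of Transversals}\label{s6}

Define {\it boxes} and {\it ray segments} by
$$Q(x,t)=\Phi_r([x-t,x+t]+i[0,t]),\qquad P(x,t)=\Phi_r(x+i[0,t]).$$
Our aim is to bound
$$K_n=\sup_xN_{I(x,20t_n)}(Q(x,t_n))$$
independently of $r$. In this section we reduce that problem to the corresponding one for
$$B_n=\sup_xN_{I(x,t_n)}(P(x,3t_n)).$$
If a box is degenerate, there are many short paths from it to distant sectors. The dynamics produces such paths everywhere around the disk. Planarity then forces a single ray to cross many of them.

\begin{prop}[Degeneration is seen by a ray]\label{cross}
$K_n\leq CB_n$.
\end{prop}

\begin{proof}
Write $t=t_n$, $T=I(x,20t)$ and $K=N_T(Q(x,t))$. For $0\leq k<q_n$, let $Z_k$ be a maximal $1$-separated subset of $Q(x+k\theta,t)$ for the distance $d_{T_k}$. By Proposition \ref{pull}(a), $\#Z_k\geq cK$.

\medskip
{\it Step 1: Random transversals.} Choose $z\in Z_k$ uniformly. Put $\delta=\delta_{T_k}(z)$, and let $z^*$ be a point of $\partial D_{T_k}$ nearest to $z$. Choose $u$ uniformly in $[\delta/2,\delta]$. Go straight from $z$ toward $z^*$ until reaching the circle of center $z^*$ and radius $u$. Then follow this circle counterclockwise until it first meets $\partial D_{T_k}$. It does meet it, because $\CC\smallsetminus D_{T_k}$ is connected and unbounded. Call the resulting path $\sigma_k$, and call $\delta$ its {\it size}. The path stays within $2\delta$ of $z$. Both of its endpoints lie in $\overline{\Delta_r}$. Their angles $\alpha_k$ and $\beta_k$ are at a distance $L_k\geq19t$ from each other. The paths for different $k$ are chosen independently.

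We claim that, for every Euclidean disk $W$ of radius $\rho$,
\begin{equation}\label{hit}
\operatorname{Prob}\{\sigma_k\text{ meets }W\text{ and has size}\geq\rho/4\}\leq C/K.
\end{equation}
Indeed, the disks of center $z$ and radius $c\,\delta_{T_k}(z)$, for $z\in Z_k$, are disjoint. So for each $j\geq-2$ there are boundedly many $z$ with $2^j\rho\leq\delta_{T_k}(z)<2^{j+1}\rho$ from which a path can reach $W$. The indices $j\leq2$ thus contribute at most $C/K$. Let $j\geq3$. Given $z$, the circular part of the path meets $W$ with probability at most $C2^{-j}$, and these bounds are summable. The straight part can meet $W$ only if the center of $W$ is within $3\delta/4$ of $z$, hence within bounded $d_{T_k}$-distance of $z$. This happens for boundedly many $z$ in all. The claim follows.

Note that the size condition in \eqref{hit} is automatic if $\sigma_k$ meets $W$ and is not contained in $2W$.

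\medskip
{\it Step 2: Intersections are unlikely.} Let $k\neq k'$. Condition on $\sigma_{k'}$, and apply \eqref{hit} to the disk about its starting point whose radius is twice its size. The probability that $\sigma_k$ meets $\sigma_{k'}$ and has at least the same size is at most $C/K$. By symmetry,
\begin{equation}\label{pp}
\operatorname{Prob}\{\sigma_k\cap\sigma_{k'}\neq\emptyset\}\leq C/K.
\end{equation}

Next fix an angle $\alpha$ and consider the full ray $\Phi_r(\alpha+i[0,\infty))$. Its part $P(\alpha,3t)$ is covered by $CB_n$ disks $W$ with $2W\subset D_{I(\alpha,t)}$. Since $L_k\geq19t$, one endpoint of $\sigma_k$ lies outside $D_{I(\alpha,t)}$. So \eqref{hit} applies to each of these disks. To reach the rest of the ray, $\sigma_k$ must cross the arc $\Phi_r(\overline{T_k}+3it)$. By Koebe's theorem, this arc is covered by boundedly many disks $W$ such that $2W$ consists of points of depth greater than $2t$. The starting point of $\sigma_k$ is in none of these doubles, so \eqref{hit} applies again. Therefore
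\begin{equation}\label{pr}
\operatorname{Prob}\{\sigma_k\text{ meets a given full ray}\}\leq CB_n/K.
\end{equation}

\medskip
{\it Step 3: Intersections are forced.} Let $m_k$ be a median of $L_k$, and choose $k$ for which $m_k$ is smallest. With probability at least $1/4$, we have $L_k\leq m_k$ and $\beta_k$ lies on a prescribed side of $\alpha_k$. Say $\beta_k=\alpha_k+L_k$; the other case is symmetric. Choose $0\leq k'<q_n$ with $(k'-k)\theta\in[3t,7t]$ modulo $1$. Then $\alpha_{k'}-\alpha_k\in[t,9t]$, so $\alpha_{k'}$ lies in the open arc from $\alpha_k$ to $\beta_k$.

Independently, with probability at least $1/2$, we have $L_{k'}\geq m_{k'}\geq m_k$. If both events occur, then $L_{k'}\geq L_k$, so $\beta_{k'}$ lies outside the closed arc from $\alpha_k$ to $\beta_k$. Thus the pairs $\{\alpha_k,\beta_k\}$ and $\{\alpha_{k'},\beta_{k'}\}$ are linked with probability at least $1/8$.

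Prolong each of the two paths to $\infty$ along the rays through its endpoints. When the pairs are linked, the prolonged paths must intersect in $\CC$. Rays of distinct angles are disjoint. So either the two original paths meet, or one of them meets one of the two rays determined by the other. By independence, \eqref{pp} and \eqref{pr} give $1/8\leq CB_n/K$.
\end{proof}

\section{Comparison of Two Scales}\label{s7}

Put
$$A_n=\sup_xN_{I(x,30t_n)}(P(x,t_n)).$$
We show that a ray segment at a fine scale has a much smaller covering number when measured at a coarse scale. The reason is that many of its images must share one coarse box.

\begin{prop}\label{rays}
Let $\lambda\geq30$ be an integer, and suppose that $q_m\geq\lambda q_n$. Then for every $x$,
$$N_{I(x,30t_n)}(P(x,t_m))\leq C\sqrt{A_mK_n/\lambda}+C(\lambda).$$
\end{prop}

\begin{proof}
Write $P=P(x,t_m)$, $S=I(x,30t_m)$ and $T=I(x,30t_n)$. Put $P_k=f^{\circ k}(P)=P(x+k\theta,t_m)$ and $S_k=S+k\theta$.

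\medskip
{\it Step 1: One image is short.} By the pigeonhole principle, there are an angle $x'$ and a set $\mathcal K$ of $\lambda$ integers in $[0,\lambda q_n)$ such that $x+k\theta$ is within $t_n$ of $x'$ for all $k\in\mathcal K$. Put $T'=I(x',20t_n)$. For $k\in\mathcal K$ we have
$$S_k\subset T'\subset T_k,\qquad P_k\subset Q(x',t_n).$$
Choose a maximal $1$-separated subset of $P_k$ for $d_{S_k}$, and let $\mathcal B_k$ be the family of closed unit $d_{S_k}$-balls about its points. These balls cover $P_k$, they have bounded overlap, and there are at most $CA_m$ of them.

The overlap is still bounded when all $k\in\mathcal K$ are taken together. Indeed, if $w$ lies in a ball of $\mathcal B_k$, then $\omega_w(S_k)\geq1/6$ by Lemma \ref{beurling}. On the other hand, $\sum_k\omega_w(S_k)\leq C$ by \eqref{mult}, since $k<q_m$.

All these balls lie in the unit $d_{T'}$-neighborhood of $Q(x',t_n)$, which has hyperbolic area at most $CK_n$. On a ball $B\in\mathcal B_k$, the hyperbolic densities of $D_{S_k}$ and $D_{T'}$ both vary by bounded factors. So $(\diam_{T'}B)^2$ is at most $C$ times the hyperbolic area of $B$ in $D_{T'}$. It follows that
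$$\sum_{k\in\mathcal K}\sum_{B\in\mathcal B_k}(\diam_{T'}B)^2\leq CK_n.$$
This sum has at most $C\lambda A_m$ terms, and $d_{T_k}\leq d_{T'}$. By the Cauchy--Schwarz inequality, there is a $k\in\mathcal K$ with
\begin{equation}\label{short}
\sum_{B\in\mathcal B_k}\diam_{T_k}B\leq C\sqrt{A_mK_n/\lambda}.
\end{equation}

\medskip
{\it Step 2: Pulling back.} Apply Proposition \ref{pull}(b) to $T$ and $f^{\circ k}$, with $L=C\lambda$. This gives a set $Y$ with $N_T(Y)\leq C(\lambda)$. Let $Z$ be a maximal $3$-separated subset of $P\smallsetminus Y$ for $d_T$. Then
$$N_T(P)\leq C\,\#Z+C(\lambda),$$
and we may assume that $\#Z\geq2$. For each $z\in Z$, choose a subarc $P^z\subset P$ which starts at $z$, lies in the closed unit $d_T$-ball about $z$, and ends on the boundary of that ball.

The arc $f^{\circ k}(P^z)$ has $d_{T_k}$-diameter at least $1/2$. For otherwise the $2$-Lipschitz branch of $f^{-k}$ would be defined along it and would map it back onto $P^z$, whose diameter is at least $1$. Hence the balls of $\mathcal B_k$ which meet $f^{\circ k}(P^z)$ have total $d_{T_k}$-diameter at least $1/2$.

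Conversely, a ball $B\in\mathcal B_k$ meets at most $C$ of these arcs, with $C$ {\it independent of $\lambda$}. To see this, apply Proposition \ref{pull}(a) to the fine arc $S$, for which $L\leq C$ because $k<q_m$. It shows that $P\cap f^{-k}(B)$ is covered by $C$ unit $d_S$-balls, hence by $C$ unit $d_T$-balls. Each of the latter meets boundedly many arcs $P^z$.

Thus $\#Z$ is at most $C$ times the sum in \eqref{short}.
\end{proof}

\begin{thm}[A Priori Bound]\label{bound}
With $b_n$ as in \eqref{bn}, we have $K_n\leq Cb_n$ for all $n$ and all $r\in[r_0,1)$.
\end{thm}

\begin{proof}
Fix an integer $l\geq5$, to be chosen below. Put $m=n+2l$ and $\lambda=2^l$, so that $q_m\geq\lambda q_n$. Put
$$\Lambda_n=1+\log(q_m/q_n)\leq C\sum_{j=1}^{2l}\log(1+a_{n+j}).$$
The domain $D_{I(x,t_n)}$ contains a conformal image of the half-strip over $I(x,t_n)$. So the part of $P(x,3t_n)$ of depth at least $t_m$ has hyperbolic length at most $C\Lambda_n$ in this domain. Since $30t_m\leq t_n$, it follows that $B_n\leq A_m+C\Lambda_n$. By Proposition \ref{cross},
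\begin{equation}\label{KA}
K_n\leq C(A_m+\Lambda_n).
\end{equation}
Splitting $P(x,t_n)$ in the same way and using Proposition \ref{rays}, we obtain
$$A_n\leq C\Lambda_n+C\sqrt{A_mK_n/\lambda}+C(\lambda)\leq C\,2^{-l/2}A_m+C(l)\Lambda_n.$$
The constant in front of $A_m$ does not depend on $l$. As $2^{-1/2}<(9/10)^2$, we can fix $l$ so that
\begin{equation}\label{rec}
A_n\leq(9/10)^{2l}A_{n+2l}+C\sum_{j=1}^{2l}\log(1+a_{n+j}).
\end{equation}

For fixed $r<1$, the sequence $A_m$ is bounded. Indeed, once $re^{2\pi t_m}<1$, the map $\Phi_r$ sends the rectangle $I(x,30t_m)+i(-t_m,2t_m)$ univalently into $D_{I(x,30t_m)}$, and the Schwarz lemma bounds the length of $P(x,t_m)$. Iterating \eqref{rec} therefore gives $A_n\leq Cb_n$, with $C$ independent of $r$. The theorem now follows from \eqref{KA}.
\end{proof}

\section{Jordan Curves and Quasicircles}\label{s8}

It remains to translate Theorem \ref{bound} into Euclidean terms. Put $\Phi(w)=\phi(e^{2\pi iw})$ for $\operatorname{Im}w>0$, and
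$$s_n(x)=t_n|\Phi'(x+it_n)|.$$
Write $t=t_n$ and $T=I(x,20t)$. By Koebe's theorems, $\delta_T(\Phi_r(x+it))$ is comparable to $t|\Phi_r'(x+it)|$. The box $Q(x,t)$ is connected and contains $\Phi_r(x+it)$, so its $d_T$-diameter is at most $2K_n$. By Koebe's distortion theorem,
$$\diam Q(x,t)\leq e^{CK_n}\,t|\Phi_r'(x+it)|,\qquad\dist(Q(x,t),\partial D_T)\geq e^{-CK_n}\,t|\Phi_r'(x+it)|.$$
Now use Theorem \ref{bound} and let $r\to1$. For all $w,w'\in[x-t_n,x+t_n]+i(0,t_n]$, and all $w''$ in the upper half-plane with $\operatorname{Re}w''\notin I(x,20t_n)$, we obtain
\begin{align}
|\Phi(w)-\Phi(w')|&\leq e^{Cb_n}s_n(x),\label{upper}\\
|\Phi(w)-\Phi(w'')|&\geq e^{-Cb_n}s_n(x).\label{lower}
\end{align}

\begin{thm}[Typical Siegel disks are Jordan domains]\label{jordan}
If $\liminf b_n<\infty$, as is the case for almost every $\theta$, then every relatively compact Siegel disk of rotation number $\theta$ is a Jordan domain.
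\end{thm}

\begin{proof}
Since the center is at $\infty$, the image under $\Phi$ of $[0,1]+i(0,1)$ is bounded. So $|\Phi'|^2$ is integrable on this square. By the mean value inequality,
$$s_n(x)^2\leq C\int_0^{2t_n}\!\!\int_0^1|\Phi'(u+iy)|^2\,du\,dy,$$
and therefore $s_n\to0$ uniformly. Use \eqref{upper} along a subsequence on which $b_n$ is bounded. It shows that $\Phi$ extends continuously to the real line. By \eqref{lower} along the same subsequence, the extension is injective on $\mathbb R/\mathbb Z$. Hence $\partial\Delta$ is a Jordan curve.

The Gauss measure is invariant under the shift of continued fractions, and $\log(1+a_1)$ is integrable with respect to it. So the integral of $b_n$ is a finite number independent of $n$. By Fatou's lemma, $\liminf b_n<\infty$ almost everywhere.
\end{proof}

\begin{thm}[Quasidisks in bounded type]\label{quasi}
The boundary of a relatively compact Siegel disk of bounded type is a quasicircle which contains a critical point.
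\end{thm}

\begin{proof}
Here $b_n$ and $t_n/t_{n+1}$ are bounded, and we allow constants to depend on these bounds. By Theorem \ref{jordan}, $\Phi$ maps $\mathbb R/\mathbb Z$ homeomorphically onto $\partial\Delta$. Let $x\neq x'$ be angles, and let $J$ be a shortest arc joining them. Take the least admissible $n$ with $20t_n\leq|J|$. Then $|J|\leq Ct_n$, so $J$ is covered by boundedly many arcs $I(u,t_n)$ with $u\in J$. By Koebe's theorem, $s_n(u)\leq Cs_n(x)$ for each of them. Now \eqref{upper} and \eqref{lower} give
$$\diam\Phi(J)\leq Cs_n(x)\leq C|\Phi(x)-\Phi(x')|.$$
This is Ahlfors' bounded turning condition, so $\partial\Delta$ is a quasicircle. The critical point is provided by Theorem \ref{herman}, or by \cite{GS}.
\end{proof}

\begin{cor}\label{global}
Let $X$ be the boundary of a Siegel disk, or a boundary component of a Herman ring, of a rational map $F$ of degree at least $2$. Alternatively, let $X$ be the boundary of a bounded Siegel disk of a nonlinear entire map $F$. Let $k$ be the period and $\theta$ the rotation number.
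\begin{enumerate}
\item[(a)] If $\theta$ is a Herman number, then $X$ contains a critical point of $F^{\circ k}$.
\item[(b)] If $\theta$ is of bounded type, then $X$ is a quasicircle.
\item[(c)] If $\theta$ is Diophantine and $\liminf b_n<\infty$, in particular for almost every $\theta$, then $X$ is a Jordan curve through a critical point of $F^{\circ k}$.
\end{enumerate}
\end{cor}

\begin{proof}
For Siegel disks, apply the three theorems to $f=F^{\circ k}$.

For a Herman ring, cut the sphere along an invariant curve of the ring and keep the side which contains $X$. Glue a round disk to it by means of the linearizing coordinate. The result is a Riemann sphere, on which $F^{\circ k}$ and the rotation of the new disk define a holomorphic map with a relatively compact rotation disk bounded by $X$. This disk is maximal, since otherwise some point of $X$ would lie in the Fatou set of $F$. Its rotation number is $\pm\theta$, and the hypotheses do not depend on the sign. The conclusions are invariant under conformal maps defined near $X$, so they hold on the original sphere.
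\end{proof}

\noindent
{\bf Remark.} Inequality \eqref{lower} needs only the convergence of the series \eqref{bn}. Under that weaker condition, which allows $\log a_n$ to grow like any power of $n$, distinct prime ends of $\Delta$ have disjoint impressions. What our estimates do not show, when $b_n\to\infty$, is that each impression is a single point. This is where they fall short of the full Douady--Sullivan conjecture.

\end{document}
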